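# Jacobi's derivative formula in every genus and Igusa's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jacobi's formula $\theta_{11}'=-\pi\theta_{00}\theta_{01}\theta_{10}$ has classical generalizations up to genus five, and Igusa conjectured a version for every genus. We prove that his formula is true in genus six and false in every genus $g\ge7$, even for Jacobians of curves. We then prove a corrected formula, valid in every genus. It equates a sum over the odd unimodular lattices of rank $g$ with a sum over those of rank $g+2$, and Igusa's formula consists of the terms $\mathbb Z^g$ and $\mathbb Z^{g+2}$. Finally, we show that the corrected formula generates all formulas of Jacobi type with rational characteristics.

## 1. Introduction

### The problem and previous results

For $\tau$ in the Siegel half-space $\mathcal H_g$ and $m=(m',m'')\in\mathbb Q^{2g}$, put
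$$\theta_m(\tau,z)=\sum_{x\in m'+2\mathbb Z^g}\exp \pi i\left(\tfrac14\,x\cdot\tau x+x\cdot z+\tfrac12\,x\cdot m''\right).$$
Integral $m$ give the classical half-period characteristics. For a $g\times2g$ matrix $M=(M',M'')$ with rows $m_k$, and a $(g+2)\times 2g$ matrix $N=(N',N'')$ with rows $n_k$, put
$$D(M)=\pi^{-g}\det\left(\frac{\partial\theta_{m_k}}{\partial z_j}(\tau,0)\right),\qquad P(N)=\prod_{k=1}^{g+2}\theta_{n_k}(\tau,0).$$
Both are modular forms of weight $g/2+1$. The Riemann–Jacobi problem asks which linear combinations of the $D(M)$ are polynomials in theta constants. By weight, such a polynomial is a linear combination of the $P(N)$. Enolski and Grava [EG] end their paper on Thomae formulae by raising this problem for their $Z_N$ curves. We solve it on the whole Siegel space, for all rational characteristics.

The parity of an integral characteristic is $m'\cdot m''$ mod 2. Write $\langle a,b\rangle=a'\cdot b''+a''\cdot b'$ mod 2. An integral pair $(M,N)$ is a *special fundamental system* if the rows of $M$ are odd, the rows of $N$ are even, and any three rows $a,b,c$ are *azygetic*, meaning $\langle a+b,a+c\rangle=1$. The group $\mathrm{Sp}_{2g}(\mathbb Z)$ permutes these systems transitively modulo 2 [I1, Ch. V]. Fix the system $(M_0,N_0)$ with rows
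$$m_k=(e_k,\,e_1+\dots+e_k),\qquad n_k=(e_k,\,e_1+\dots+e_{k-1})\qquad(1\le k\le g),$$
$$n_{g+1}=(0,\,e_1+\dots+e_g),\qquad n_{g+2}=(0,0).$$

For $g\le5$, the function $D(M_0)$ is a signed sum of products $P(N)$. This is due to Jacobi, Rosenhain, Riemann, Frobenius [Fr] and Fay [Fa]. Fay also showed that this fails for $g=6$. Igusa [I2, I3, I4] proposed a formula for all $g$, with a sum on both sides:
$$\sum_M\pm D(M)=\sum_N\pm P(N).\tag{$\mathrm I_g$}$$
Here $(M,N_0)$ and $(M_0,N)$ run over the special fundamental systems, modulo 2 and up to the order of the rows. The conjecture has remained open for $g\ge6$; see [GS, §1] and [HPS, Remark 2.17].

### New results

Let $\chi$ be the nontrivial character modulo 4, and let $O_n$ be the orthogonal group of $x_1^2+\dots+x_n^2$. Let $\nu_p$ be the character of $O_n(\mathbb Q_p)$ that sends the reflection in $v$ to the Hilbert symbol $(-1,v\cdot v)_p$. It factors through the spinor norm. Write $\nu=\nu_2$. Let $K_n\subset O_n(\mathbb Z_2)$ be the kernel of reduction modulo 2, and let $G_n$ be a set of representatives for $O_n(\mathbb Z_2)/K_n$.

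Let $\mathcal U_n$ be the finite set of isometry classes of positive definite odd unimodular lattices of rank $n$. These form the genus of $\mathbb Z^n$, and $O_n(\mathbb Q)$ is dense in $O_n(\mathbb Q_2)$. Hence each class contains a lattice $L\subset\mathbb Q^n$ with $L\otimes\mathbb Z_2=\mathbb Z_2^n$. We call such a lattice *adapted*, and we write $h=h(L)=[L:L\cap\mathbb Z^n]$. This number is odd.

Write $L^r$ for the matrices with $r$ columns, all in $L$. For $C\in\mathbb Z_2^{n\times2g}$, let $[C]_L$ be a set of representatives, modulo $4(L\cap\mathbb Z^n)^{2g}$, of the matrices in $L^{2g}$ that are 2-adically congruent to $C$ modulo 4. It has $h^{2g}$ elements. For adapted $L$ of rank $g$ and $g+2$ respectively, define
$$D_L=(-1)^g\,\frac{\chi(h)}{h^g}\sum_{\gamma\in G_g}\nu(\gamma)\det\gamma\sum_{M\in[\gamma M_0]_L}D(M),$$
$$P_L=\frac{\chi(h)}{h^g}\sum_{\gamma\in G_{g+2}}\nu(\gamma)\sum_{N\in[\gamma N_0]_L}P(N).$$
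We shall see that these depend only on the isometry class of $L$.

**Theorem A (Jacobi's formula in every genus).** *For every $g\ge1$,*
$$\sum_{L\in\mathcal U_g}\frac{D_L}{|O(L)|}=4\sum_{L\in\mathcal U_{g+2}}\frac{P_L}{|O(L)|}.$$
*The common value $\Xi_g$ is not zero.*

The terms $\mathbb Z^g$ and $\mathbb Z^{g+2}$ are $2^{-g}$ times the two sides of
$$(-1)^g\sum_{\gamma\in S_g\backslash G_g}\nu(\gamma)\det\gamma\;D(\gamma M_0)=\sum_{\gamma\in S_{g+2}\backslash G_{g+2}}\nu(\gamma)\,P(\gamma N_0).\tag{1.1}$$
Here $S_n$ is the group of permutation matrices, and characteristics are read modulo 4. By Lemma 5.1 below, (1.1) is $(\mathrm I_g)$ with explicit signs.

**Theorem B (Igusa's conjecture holds exactly for $g\le6$).** *Consider integral characteristics only.*

1. *For $g\le6$, formula (1.1) holds. Every linear combination of the $D(M)$ that is a polynomial in theta constants is a linear combination of $\mathrm{Sp}_{2g}(\mathbb Z)$-transforms of its left side.*
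2. *For $g\ge7$, no nonzero linear combination of the $D(M)$ is a polynomial in theta constants.*
3. *More generally, let $g\ge7$, and let $Z\subset\mathcal H_g$ be an $\mathrm{Sp}_{2g}(\mathbb Z)$-stable set whose closure contains the diagonal matrices. If a linear combination of the $D(M)$ agrees on $Z$ with a linear combination of the $P(N)$, then both vanish on $Z$. Formula $(\mathrm I_g)$ fails on $Z$ for every choice of signs.*

Part 3 applies to the set of all period matrices of curves, and to the set of all period matrices of hyperelliptic curves.

In genus six, (1.1) has 2 terms on the left and 64 on the right. In genus seven it has 8 and 960 terms, and Theorem A supplies the missing term $2^9P_L/|O(L)|$ on the right, where
$$L=\Big\{x\in\mathbb Z^9:\sum x_j\equiv0 \bmod 3\Big\}+\mathbb Z\cdot\tfrac13(1,\dots,1)\cong E_8\perp\mathbb Z .$$
The correction thus involves theta constants at points of order six.

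Let $\mathcal J$ and $\mathcal P$ be the spans of all $D(M)$ and of all $P(N)$ with rational characteristics. The group $\mathrm{Sp}_{2g}(\mathbb Q)$ acts projectively on both by the slash operator $F\mapsto F|\sigma$ of weight $g/2+1$.

**Theorem C (there are no other formulas).** *For every $g\ge1$, the space $\mathcal J\cap\mathcal P$ is irreducible under $\mathrm{Sp}_{2g}(\mathbb Q)$ and is spanned by the forms $\Xi_g|\sigma$.*

### Method and credit

Following Igusa, we regard $D(M)$ and $P(N)$ as theta series of $\mathbb Z^g$ and $\mathbb Z^{g+2}$. Our starting point is that the signs in Jacobi's formula are a spinor norm character. This dictates how to extend the formula over the whole genus.

The special role of spinor characters in codimension two goes back to Kneser [K2], and its link with unary theta series to Schulze-Pillot [SP]. Snitz [Sn] matched the theta lifts of characters of $O(3)$ and $O(1)$. Erez [Er] gave criteria for isomorphisms between lifts of characters in higher rank. We do not use these results. Theorem A requires an exact identity between particular theta series, which we obtain by counting lattices.

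Theorems A and B use only classical facts about theta functions and quadratic forms [I1, OM]. Theorem C also uses strong approximation and Howe duality.

## 2. The signs

Throughout, $n\in\{g,g+2\}$, matrices $X$ have size $n\times g$, and $q^T=\exp(\pi i\operatorname{tr}(T\tau)/4)$. The norm of a vector $v$ is $v\cdot v$. Multiplying out the theta series gives
$$\begin{aligned}D(M)&=i^g\sum_{X\in M'+2\mathbb Z^{g\times g}}\det X\;e^{\pi i\operatorname{tr}(X^tM'')/2}\,q^{X^tX},\\ P(N)&=\sum_{X\in N'+2\mathbb Z^{(g+2)\times g}}e^{\pi i\operatorname{tr}(X^tN'')/2}\,q^{X^tX}.\end{aligned}\tag{2.1}$$

**Lemma 2.1.**

(a) *The group $K_n$ is generated by reflections in vectors of $\mathbb Z_2^n$ of odd norm. Any orthonormal family congruent to $(e_r,\dots,e_n)$ modulo 2 is carried to $(e_r,\dots,e_n)$ by an element of $K_n$.*

(b) *Suppose $x_1,\dots,x_r\in\mathbb Z_2^n$ have norms $\equiv1 \bmod 4$, even mutual products, and square Gram determinant. Then their span has an orthonormal basis congruent to $(x_1,\dots,x_r)$ modulo 2.*

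*Proof.* (a) Let $u=e_n+2a$ have norm 1, so that $a\cdot a=-a_n$. After reflecting $u$ in $e_n$ if necessary, $a_n$ is odd. The reflection in $a$ then lies in $K_n$ and exchanges $u$ and $e_n$. Both claims follow by induction on $n$.

(b) The case $r=1$ is clear. If $r>1$, one of $x_1$ and $x_1+2x_2$ has norm $\equiv 1 \bmod 8$. Rescale it to norm 1, project $x_2,\dots,x_r$ to its orthogonal complement, and use induction. These operations do not change the vectors modulo 2. ∎

Let $E$ be the $n\times g$ matrix with columns $e_1,\dots,e_g$. Define $f_n$ on $\mathbb Z_2^{n\times g}$ to be zero unless $X\equiv E \bmod 2$, and put
$$f_n(E+2A)=(-1)^{\sum_{j<k\le g+1}A_{kj}},$$
where the sum runs over the entries that exist. From the definitions of $M_0$ and $N_0$, and from $\chi(\det(I+2A))=(-1)^{\operatorname{tr}A}$, we get for $X\equiv E\bmod 2$
$$i^{\operatorname{tr}(X^tM_0'')}=i^g\chi(\det X)f_g(X),\qquad i^{\operatorname{tr}(X^tN_0'')}=f_{g+2}(X).\tag{2.2}$$
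Put
$$s_g(X)=\sum_{\gamma\in G_g}\nu(\gamma)f_g(\gamma^{-1}X),\qquad s_{g+2}(X)=\frac12\sum_{\gamma\in G_{g+2}}\nu(\gamma)f_{g+2}(\gamma^{-1}X).$$
Let $\mathcal T=\{X^tX: X\in I+2\mathbb Z_2^{g\times g}\}$. We write $(X;0)$ for $X$ with two zero rows appended.

**Lemma 2.2.**

(a) *We have $s_n(\gamma X)=\nu(\gamma)s_n(X)$ for $\gamma\in O_n(\mathbb Z_2)$.*

(b) *If $X\equiv I \bmod 2$, then $s_{g+2}(X;0)=s_g(X)=f_g(X)$.*

(c) *If $s_n(X)\ne0$, then $X^tX\in\mathcal T$.*

*Proof.* (a) It suffices to prove $f_n(\gamma X)=\nu(\gamma)f_n(X)$ for $\gamma\in K_n$. By Lemma 2.1 we may take $\gamma$ to be the reflection in a vector $v$ with an odd number $w$ of odd coordinates.

This reflection adds $v_kv_j$ to $A_{kj}$ modulo 2. It therefore multiplies $f_n$ by $(-1)^{\binom{w'}2}$, where $w'\in\{w,w-1\}$ counts the odd coordinates of index at most $g+1$. Since $w$ is odd, this sign is $\chi(w)=\chi(v\cdot v)=\nu(\gamma)$.

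(b) Only the identity class contributes to $s_g(X)$. Two classes in $G_{g+2}$ fix $E$ modulo 2: the identity and the transposition of the last two coordinates. Both have $\nu=1$. Let $\alpha_1,\alpha_2$ be the sums of the entries in the last two rows of $A$. Then $s_{g+2}(E+2A)$ equals $f_{g+2}(E+2A)$ if $\alpha_1\equiv\alpha_2\bmod 2$, and is zero otherwise. This gives (b).

(c) The case $n=g$ is clear. For $n=g+2$ we may assume $X=E+2A$ with $\alpha_1\equiv\alpha_2 \bmod 2$. The orthogonal complement of the columns of $X$ has a basis $u_a=e_{g+a}+2b_a$, $a=1,2$, where $b_a\in\mathbb Z_2^g$ is congruent modulo 2 to row $g+a$ of $A$. Then
$$u_a\cdot u_a\equiv1+4\alpha_a \bmod 8,\qquad u_1\cdot u_2\equiv0 \bmod 4,$$
so the Gram determinant is a square. By Lemma 2.1, an element of $K_n$ carries this complement to the span of $e_{g+1},e_{g+2}$. It carries $X$ to some $(X_1;0)$ with $X_1\equiv I\bmod 2$. ∎

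**Lemma 2.3.** *For adapted $L$,*
$$D_L=\chi(h)\sum_{X\in L^g}s_g(X)\chi(\det X)\det X\;q^{X^tX},\qquad P_L=2\chi(h)\sum_{X\in L^g}s_{g+2}(X)\,q^{X^tX}.$$

*Proof.* Fix $\gamma$ and sum (2.1) over $N\in[\gamma N_0]_L$. The halves $N'$ and $N''$ vary independently, and $N''=N_1''+4B$ with $B\in(L/L\cap\mathbb Z^n)^g$.

Every $X$ that occurs has columns in $L+\mathbb Z^n$, the dual of $L\cap\mathbb Z^n$. Summing over $B$ therefore multiplies its term by $h^g$ if $X\in L^g$, and kills it otherwise. As $N'$ varies, each $X\in L^g$ with $X\equiv\gamma E \bmod 2$ occurs exactly once, because $h$ is odd. By (2.2), its phase is $f_{g+2}(\gamma^{-1}X)$. This proves the formula for $P_L$.

The proof for $D_L$ is the same. The phase is now $i^g\det\gamma\;\chi(\det X)f_g(\gamma^{-1}X)$. ∎

## 3. An identity at the odd primes

Let $p$ be odd. For self-dual lattices $L,L'$ in a quadratic space over $\mathbb Q_p$, put $\varepsilon(L,L')=\chi([L:L\cap L'])$.

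We use two standard facts. First, there are orthogonal splittings
$$L=L_1\perp\bigoplus_i\langle e_i,f_i\rangle,\qquad L'=L_1\perp\bigoplus_i\langle p^{a_i}e_i,\,p^{-a_i}f_i\rangle,$$
with hyperbolic pairs $e_i,f_i$. Second, isometries of $L$ have unit spinor norm. It follows that the orthogonal group is transitive on self-dual lattices, and that
$$\varepsilon(L,\gamma L)=\nu_p(\gamma),\qquad \varepsilon(L,L'')=\varepsilon(L,L')\,\varepsilon(L',L'').\tag{3.1}$$
In $\mathbb Q_p^n$ we abbreviate $\varepsilon(L)=\varepsilon(\mathbb Z_p^n,L)$.

**Proposition 3.1.** *Let $U=\mathbb Q_p^g$ and $B=\mathbb Q_p^2$. Let $\Lambda\subset U$ be an integral lattice of rank $g$ whose determinant has valuation $2k$. Let $\mathcal L_p$ be the set of self-dual lattices $L\subset U\perp B$ containing $\Lambda$. If $p\equiv1 \bmod 4$, fix a nonzero isotropic $e\in B$ and require also $L\cap\mathbb Q_pe=\mathbb Z_pe$. Then*
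$$\sum_{L\in\mathcal L_p}\varepsilon(L)=(\chi(p)p)^k\sum_{\substack{\Lambda\subset L\subset U\\ L\text{ self-dual}}}\varepsilon(L).$$

*Proof for $p\equiv1 \bmod 4$.* All signs are $+1$. Complete $e$ to a hyperbolic pair $e,f$ of $B$. A self-dual $L$ with $L\cap\mathbb Q_pe=\mathbb Z_pe$ splits off a hyperbolic plane containing $e$. So it has the form
$$\mathbb Z_pe+\mathbb Z_p\left(f+u-\tfrac12(u\cdot u)e\right)+\{x-(x\cdot u)e:\ x\in L_1\},$$
for a unique self-dual $L_1\subset U$ and a unique $u\in U/L_1$. It contains $\Lambda$ exactly when $\Lambda\subset L_1$ and $u$ lies in the dual lattice $\Lambda^*$. Each $L_1\supset\Lambda$ therefore occurs $[\Lambda^*:L_1]=p^k$ times. ∎

For the rest of this section let $p\equiv3 \bmod 4$. We evaluate both sums as products.

For an $\mathbb F_p$-space $S$ of dimension $r$, put $\mu(S)=\mu_r=(-1)^rp^{r(r-1)/2}$. This is the Möbius function of the lattice of subspaces, so its sum over the subspaces of a nonzero space is zero. For a nondegenerate quadratic space $Q$ over $\mathbb F_p$, put
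$$\operatorname{St}(Q)=\sum_{S\subset Q\text{ totally isotropic}}\mu(S).$$
Up to sign this is the dimension of the Steinberg representation, by the Solomon–Tits theorem. We need only the following consequence, which we prove directly.

**Lemma 3.2.** *If $\bar B$ is the anisotropic plane over $\mathbb F_p$, then $\operatorname{St}(Q\perp\bar B)=(-p)^{\dim Q}\operatorname{St}(Q)$.*

*Proof.* Let $H$ be a hyperbolic plane and $e\in H$ a nonzero isotropic vector. We first show
$$\operatorname{St}(Q\perp H)=-p^{\dim Q}\operatorname{St}(Q).\tag{3.2}$$
The terms with $S\subset e^\perp$ cancel. Indeed, an $r$-dimensional $S\ni e$ has $p^{r-1}$ hyperplanes not containing $e$, and $\mu_r=-p^{r-1}\mu_{r-1}$.

Every other $r$-dimensional $S$ contains $p^{r-1}$ vectors $f$ with $e\cdot f=1$. There are $p^{\dim Q}$ isotropic vectors $f$ with $e\cdot f=1$. The $S$ containing a given $f$ correspond to the totally isotropic subspaces of $\langle e,f\rangle^\perp\cong Q$. Counting pairs $(S,f)$ gives (3.2).

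By (3.2), the lemma reduces to anisotropic $Q$, where $\operatorname{St}(Q)=1$. If $\dim Q=0,1,2$, then $Q\perp\bar B$ has Witt index $0,1,2$, and (3.2) gives the values $1,-p,p^2$. ∎

Fix a self-dual lattice $L_0$ in a quadratic space over $\mathbb Q_p$. For an integral lattice $\Lambda$ of full rank, put
$$\Phi(\Lambda)=\sum_{L\supset\Lambda\text{ self-dual}}\varepsilon(L_0,L).$$
If an orthogonal basis of $\Lambda$ contains a vector whose norm has odd valuation, then $\Phi(\Lambda)=0$. This is because the reflection in that vector preserves $\Lambda$ and reverses every sign, by (3.1).

**Lemma 3.3.** *Let $v_i$ be an orthogonal basis of $L_0$, and let $\Lambda=\bigoplus p^{k_i}\mathbb Z_pv_i$ with $k_i\ge0$. Put $Q_j=\bigoplus_{k_i\ge j}\mathbb F_pv_i$. Then*
$$\Phi(\Lambda)=\prod_{j\ge1}\operatorname{St}(Q_j).$$

*Proof.* First take $\Lambda=pL_0$. For self-dual $L\supset pL_0$, the image $S$ of $pL$ in $L_0/pL_0$ is totally isotropic. If $\dim S=r$, then $\varepsilon(L_0,L)=(-1)^r$. The space $S$ determines $L+L_0$ and its dual $L\cap L_0$, whose quotient is a split $\mathbb F_p$-space of dimension $2r$. The possible $L$ correspond to the maximal isotropic subspaces complementary to the image of $L_0$. These are parametrized by alternating $r\times r$ matrices, so there are $p^{r(r-1)/2}$ of them. Hence
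$$\Phi(pL_0)=\operatorname{St}(L_0/pL_0).\tag{3.3}$$

In general, use induction on $\sum k_i$, over all ambient spaces. The case $\Lambda=L_0$ is trivial. Let $c=\max k_i\ge1$, and write $\Lambda=\Lambda'\perp p^cW$, where $W$ is spanned by the $v_i$ with $k_i=c$.

*Every self-dual $L\supset\Lambda$ contains $p^{c-1}x$ for some $x\in W\setminus pW$.* If $L\subset\Lambda'^*\perp p^{1-c}W$, this follows by taking duals. Otherwise $L$ contains some $y+p^{-c}x$ with $y\in\Lambda'^*$ and $x\in W\setminus pW$. Multiply by $p^{2c-1}$ and use $p^{2c-1}y\in\Lambda'$.

For a subspace $S\subset Q_c=W/pW$, let $W_S\subset W$ be its preimage, and put $\Lambda_S=\Lambda'\perp p^{c-1}W_S$. For fixed $L$, the $S$ with $\Lambda_S\subset L$ are the subspaces of a nonzero space, by the preceding paragraph. Therefore
$$\sum_{S\subset Q_c}\mu(S)\,\Phi(\Lambda_S)=0.$$

The norms in an orthogonal basis of $W_S$ have valuations $0$, $1$ or $2$. These valuations sum to $2\operatorname{codim}S$, and the number equal to $0$ is the rank of the form on $S$. If $S$ is degenerate, valuation 1 must occur, so $\Phi(\Lambda_S)=0$.

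If $S\neq0$ is nondegenerate, lift $Q_c=S\perp S^\perp$ to $W=W_1\perp W_2$. Then $\Lambda_S=\Lambda'\perp p^{c-1}W_1\perp p^cW_2$, and the induction hypothesis applies. We obtain
$$\Phi(\Lambda)=\prod_{1\le j<c}\operatorname{St}(Q_j)\cdot\Big(-\sum_{S\ne0\text{ nondegenerate}}\mu(S)\operatorname{St}(S^\perp)\Big).$$
Apply this same equation to the lattice $pW$ in $\mathbb Q_pW$. By (3.3), the bracket equals $\operatorname{St}(Q_c)$. ∎

*Proof of Proposition 3.1 for $p\equiv3 \bmod 4$.* Let $L\in\mathcal L_p$ and $u+b\in L$, with $u\in U$ and $b\in B$. Then $u\in\Lambda^*$ and $u\cdot u+b\cdot b\in\mathbb Z_p$. Since $B$ is anisotropic, $b\in p^{-K}\mathbb Z_p^2$ for some $K\ge k$ depending only on $\Lambda$. Taking duals gives $L\supset\Lambda\perp p^K\mathbb Z_p^2$. So we must show
$$\Phi(\Lambda\perp p^K\mathbb Z_p^2)=(-p)^k\,\Phi(\Lambda).$$
Choose an orthogonal basis of $\Lambda$. If some norm has odd valuation, both sides vanish. Otherwise $\Lambda$ has the form in Lemma 3.3, for some $L_0$. Changing the reference lattices to $L_0$ and $L_0\perp\mathbb Z_p^2$ multiplies both sides by the same sign. Lemmas 3.3 and 3.2 now give
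$$\Phi(\Lambda\perp p^K\mathbb Z_p^2)=\prod_{j=1}^K\operatorname{St}(Q_j\perp\bar B)=(-p)^{\sum_j\dim Q_j}\,\Phi(\Lambda).$$
Finally, $\sum_j\dim Q_j=\sum_i k_i=k$. ∎

## 4. Proof of Theorem A

Let $\Gamma_n=O_n(\mathbb Q)\cap O_n(\mathbb Z_2)$. Isometries between adapted lattices lie in $\Gamma_n$. Rational spinor norms are positive, so Hilbert reciprocity gives $\prod_p\nu_p(\gamma)=1$ on $O_n(\mathbb Q)$. Also $\chi(h(L))=\prod_{p\ne2}\varepsilon(L_p)$, where $L_p=L\otimes\mathbb Z_p$. By (3.1) and Lemma 2.2(a), the weight $\chi(h(L))s_n(X)$ of a pair $(L,X)$ is therefore $\Gamma_n$-invariant. In particular, $D_L$ and $P_L$ depend only on the class of $L$.

For an integral symmetric matrix $T$, put
$$c_n(T)=\sum_{L\in\mathcal U_n}\frac{\chi(h(L))}{|O(L)|}\sum_{X\in L^g,\ X^tX=T}s_n(X).$$
This is the sum of the weights over the $\Gamma_n$-orbits of pairs $(L,X)$, each divided by the order of its stabilizer. Clearly $c_g(T)=0$ unless $\det T$ is a square. By Lemma 2.3, we must prove
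$$8c_{g+2}(T)=\begin{cases}\chi(d)\,d\;c_g(T)&\text{if }\det T=d^2,\\0&\text{if }\det T\text{ is not a square.}\end{cases}\tag{4.1}$$
By Lemma 2.2(c) we may assume $T\in\mathcal T$. We may also assume that a pair $(L^0,Y)$ exists for $n=g+2$, since otherwise none exists for $n=g$ either.

**Reduction to one matrix.** If $X\in\mathbb Z_2^{n\times g}$ and $X^tX=T$, the columns of $X$ span a unimodular lattice. By Witt cancellation, their orthogonal complement is isometric to $\mathbb Q_2^{n-g}$. The only self-dual lattice in $\mathbb Q_2^2$ is $\mathbb Z_2^2$, because it is the set of all vectors of integral norm. So $\mathbb Z_2^n$ is the only self-dual lattice containing the columns of $X$. Witt's extension theorem now shows that $\Gamma_n$ is transitive on the rational 2-integral solutions of $X^tX=T$.

Put $\Lambda=Y\mathbb Z^g$, $U=\mathbb Q\Lambda$ and $B=U^\perp$. Let $\mathcal L$ be the set of unimodular lattices in $\mathbb Q^{g+2}$ containing $\Lambda$. All of them are adapted. The stabilizer of $Y$ is $O(B)$. Passing to its subgroup $SO(B)$ of index two gives
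$$8c_{g+2}(T)=4s_{g+2}(Y)\sum_{L\in SO(B)\backslash\mathcal L}\frac{\chi(h(L))}{|SO(B)\cap O(L)|}.\tag{4.2}$$

**Case 1: $\det T$ is not a square.** The determinant of $B$ is $\det T$ modulo squares. So there is a prime $p\equiv3 \bmod 4$ at which $B$ is hyperbolic. Let $t=\operatorname{diag}(p,p^{-1})\in SO(B_p)$ act on $\mathcal L$ by changing only the $p$-component of a lattice. This action commutes with $SO(B)$. It reverses every sign, since $\nu_p(t)=-1$. Hence (4.2) is zero.

**Case 2: $\det T=d^2$.** Now $B$ is $\mathbb Q(i)$ with the form $a|z|^2$, for some rational $a>0$, and $SO(B)$ is the group of elements of norm one. For each $p\equiv1 \bmod 4$, choose an isotropic $e_p\in B_p$ that is primitive in $L^0_p$. Define $r_p(L)$ by
$$L_p\cap\mathbb Q_pe_p=p^{r_p(L)}\mathbb Z_pe_p.$$
The group $SO(B)$ translates the vector $(r_p)\in\bigoplus_p\mathbb Z$. By unique factorization in $\mathbb Z[i]$, this action on $\bigoplus_p\mathbb Z$ is transitive, with stabilizer $\{\pm1,\pm i\}$. So four times the sum in (4.2) is the sum of $\chi(h(L))$ over all $L\in\mathcal L$ with every $r_p(L)=0$. A lattice is determined by its completions, and we obtain
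$$8c_{g+2}(T)=s_{g+2}(Y)\prod_{p\ne2}\ \sum_{L\in\mathcal L_p}\varepsilon(L).\tag{4.3}$$
Here $\mathcal L_p$ is defined as in Proposition 3.1, and almost all factors are 1.

Suppose $a$ has odd valuation at some $p\equiv3 \bmod 4$. A reflection in a vector of $B_p$ then preserves $\mathcal L_p$ and reverses signs, so (4.3) vanishes. Moreover $B\not\cong\mathbb Q^2$, so $U\not\cong\mathbb Q^g$, and $c_g(T)=0$ as well.

Otherwise $B\cong\mathbb Q^2$ and $U\cong\mathbb Q^g$. Then $T=X^tX$ for a rational square matrix $X$. Since $T\in\mathcal T$ and $O_g(\mathbb Q)$ is dense in $O_g(\mathbb Q_2)$, we may take $X\equiv I \bmod 2$. By the transitivity proved above, we may take $Y=(X;0)$, and
$$c_g(T)=s_g(X)\prod_{p\ne2}\ \sum_{\substack{\Lambda_p\subset L\subset U_p\\L\text{ self-dual}}}\varepsilon(L).$$
Lemma 2.2(b) and Proposition 3.1 turn (4.3) into (4.1).

Finally, $c_g(I)=1$, so $\Xi_g\ne0$. ∎

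## 5. Proof of Theorem B

### Identifying Igusa's formula

**Lemma 5.1.** *The map $\gamma\mapsto\gamma M_0 \bmod 2$ is a bijection from $G_g$ onto the set of $M$ for which $(M,N_0)$ is a special fundamental system. The same holds for $G_{g+2}$ and the systems $(M_0,N)$.*

*Proof.* For a set $S$ of rows of $(M_0,N_0)$, let $c_S$ be their sum. The azygetic condition gives $\langle c_S,c_{S'}\rangle=|S\cap S'|$ mod 2 when $|S|$ and $|S'|$ are even. Hence every characteristic is $c_S$ for a set $S$ of odd size, unique up to complement. Its parity is the number of odd rows in $S$ plus $(|S|-1)/2$.

Let $(M_0,N)$ be special fundamental. A row $c_S$ of $N$ is azygetic with every pair of rows of $M_0$, so $S$ contains all or none of the rows of $M_0$. Take the $S$ that contains none. The remaining conditions say exactly that $|S|\equiv1 \bmod 4$ for each row, and that $|S\cap S'|$ is even for distinct rows. By Lemma 2.1(b), these conditions describe the reductions of $O_{g+2}(\mathbb Z_2)$ modulo 2. The argument for $M$ is the same. ∎

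For $n\le5$, these conditions allow only permutation matrices. For $n=6$ there is one further coset of $S_6$, represented by the reflection $\rho$ in $(1,\dots,1)$.

We have $\mathcal U_n=\{\mathbb Z^n\}$ for $n\le8$ [K1]. Theorem A therefore proves (1.1) for $g\le6$.

### Reduction to one fundamental system

Let $Z$ be as in part 3, now with $g$ arbitrary. The choice $Z=\mathcal H_g$ is allowed. Suppose that $F=\sum a_MD(M)$ and $G=\sum b_NP(N)$ agree on $Z$. We may assume that the rows of each $M$ are odd and those of each $N$ are even, since the other terms vanish. The following comparison of characters follows Igusa [I2].

Consider three families of operators:

- the substitutions $\tau\mapsto\tau+2S$, for integral symmetric $S$;
- their conjugates by the slash operator of $\tau\mapsto-\tau^{-1}$;
- the substitutions $\tau\mapsto A\tau A^t$, for $A^{-1}=I+2K\in GL_g(\mathbb Z)$.

They preserve vanishing on $Z$. By (2.1), and because inversion exchanges the two halves of a characteristic, $P(N)$ is an eigenfunction with respective eigenvalues
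$$i^{\operatorname{tr}(SN'^tN')},\qquad i^{\operatorname{tr}(SN''^tN'')},\qquad(-1)^{\operatorname{tr}(K^tN'^tN'')}.$$
The same holds for $D(M)$, with an extra factor $\det A=(-1)^{\operatorname{tr}K}$ in the last eigenvalue.

Splitting into eigencomponents, we may assume that all terms of $F$ and $G$ have the same eigenvalues. If one of the two sums is empty, both vanish on $Z$. Otherwise, stack any $M$ and any $N$ that occur into a $(2g+2)\times2g$ matrix $C$. Equality of eigenvalues gives
$$C^tC\equiv\begin{pmatrix}0&I\\I&0\end{pmatrix}\bmod2.$$
So the columns of $C$ form a symplectic basis of the even-weight vectors in $\mathbb F_2^{2g+2}$, modulo $(1,\dots,1)$. Consequently $\langle uC,vC\rangle=u\cdot v$ for even-weight row vectors $u,v$. Taking $u=e_i+e_j$ and $v=e_i+e_k$ shows that $(M,N)$ is a special fundamental system.

After applying an element of $\mathrm{Sp}_{2g}(\mathbb Z)$, we may assume that $N_0$ occurs in $G$. By Lemma 5.1, $F$ is then a linear combination of the $D(\gamma M_0)$ with $\gamma\in G_g$. This completes part 1 for $g\le5$.

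In general, (2.1) gives
$$F=\sum_{X\in\mathbb Z^{g\times g}}\phi(X)\det X\;q^{X^tX},\qquad G=\sum_{Y\in\mathbb Z^{(g+2)\times g}}\psi(Y)\,q^{Y^tY}.$$
Here $\phi$ and $\psi$ depend only on residues modulo 4, and $\phi(X)=0$ unless $\det X$ is odd. By averaging, we may assume that $\phi(X)\det X$ and $\psi(Y)$ are invariant under signed permutations of the rows.

### Two test lattices

For $r=6,7$, let $\Lambda_r=\{x\in\mathbb Z^r:\sum x_j\equiv0 \bmod 3\}$. It has the basis $\alpha_j=e_j-e_{j+1}$ $(1\le j<r)$ and $w=e_1+e_2+e_3$.

**Lemma 5.2.** *Up to signed permutations, the only isometric embedding of $\Lambda_7$ into $\mathbb Z^s$, $s\geq7$, is the inclusion. For $\Lambda_6$ and $s\ge6$, the only embeddings are the inclusion and $\rho$.*

*Proof.* Vectors of norm 2 have the form $\pm e_j\pm e_k$. We may assume that $\alpha_1$ and $\alpha_2$ are fixed. The image of $\alpha_3$ is then $e_3-e_4$, after a signed permutation, or else $-e_1-e_2$. The second choice is congruent to $\alpha_1$ modulo 2. This is impossible, because $\alpha_4\cdot\alpha_3$ is odd and $\alpha_4\cdot\alpha_1$ is even.

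For $j\ge4$, the first $j-1$ coordinates of the image of $\alpha_j$ are equal, hence zero. So, inductively, all $\alpha_j$ may be assumed fixed.

The image of $w$ is now $(a+1,a+1,a+1,a,\dots,a,z)$, with $z\in\mathbb Z^{s-r}$ and
$$3(a+1)^2+(r-3)a^2+z\cdot z=3.$$
For $r=7$ this forces $a=0$ and $z=0$. For $r=6$ it also allows $a=-1$ and $z=0$, which is $\rho$. ∎

Put $\Lambda_*=\Lambda_7\perp\mathbb Z^{g-7}$ for $g\ge7$, and $\Lambda_*=\Lambda_6$ for $g=6$.

**Lemma 5.3.** *The coefficient of $q^T$ in $F-G$ is zero whenever $T$ is the Gram matrix of a basis of $\mathbb Z^g$ or of $\Lambda_*$.*

*Proof.* Since $Z$ is stable under $GL_g(\mathbb Z)$, it suffices to treat one basis of each lattice, for an arbitrary integral theta relation on $Z$. Use the standard basis of $\mathbb Z^g$, and the basis above together with unit vectors for $\Lambda_*$. In both cases $|T_{jk}|\le1$ and $T_{jj}T_{kk}<9$ for $j\ne k$.

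The function $F-G$ vanishes at $\Delta+S$, for all diagonal $\Delta\in\mathcal H_g$ and all integral symmetric $S$. Apply Fourier inversion in $\Delta$ and $S$. It shows that the coefficients of $q^{T'}$ sum to zero over all $T'\equiv T \bmod 4$ with the same diagonal as $T$. Such a $T'$, being positive semidefinite, has $|T'_{jk}|<3$ off the diagonal. Hence $T'=T$. ∎

### Conclusion

Let $g\ge7$ and let $\det X$ be odd. Since $GL_g(\mathbb Z)\to GL_g(\mathbb Z/4)$ is surjective, there are basis matrices $X_1$ of $\mathbb Z^g$ and $X_2$ of $\Lambda_*$, both congruent to $X$ modulo 4.

Unit vectors split off, so by Lemma 5.2 the integral solutions of $Y^tY=X_j^tX_j$ form one orbit under signed permutations. This holds both with $g$ rows and with $g+2$ rows. Lemma 5.3 gives
$$|O_g(\mathbb Z)|\;\phi(X)\det X_j=\tfrac18|O_{g+2}(\mathbb Z)|\;\psi(X;0)\qquad(j=1,2).\tag{5.1}$$
But $|\det X_1|=1$ and $|\det X_2|=3$. Hence $\phi(X)=0$. Thus $F=0$, and $G$ vanishes on $Z$.

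The left side of $(\mathrm I_g)$ has a nonzero coefficient at $q^I$ for every choice of signs, since only $M_0$ contributes to it. By the proof of Lemma 5.3, it does not vanish on $Z$. This proves parts 2 and 3.

It remains to finish part 1 for $g=6$. After subtracting a multiple of (1.1), $F$ is a multiple of $D(M_0)$. We show that $F=0$, which also recovers Fay's result. Take $X=I$, and $X_1,X_2$ as above. The solutions for $X_2$ now form two orbits, represented by $X_2$ and $\rho X_2$.

We have $\phi(\rho X_2)=0$, because $\rho$ is not a permutation matrix modulo 2. Equation (5.1) with $j=1$ still holds for every matrix of odd determinant, so $\psi(\rho X_2;0)=0$ too. The second orbit therefore contributes nothing, and (5.1) holds for $X=I$ with $j=2$ as well. So $\phi(I)=0$ and $F=0$. ∎

## 6. Proof of Theorem C

Let $\mathbb A_f$ be the ring of finite adeles. Let $\mathcal S_n$ be the space of locally constant, compactly supported functions on $\mathbb A_f^{n\times g}$. The group $O_n(\mathbb A_f)$ acts on it by $(x\varphi)(X)=\varphi(x^{-1}X)$. Summing over rational $X$, put
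$$\vartheta_g(\varphi)=\sum_X\varphi(X)\det X\;q^{X^tX},\qquad\vartheta_{g+2}(\varphi)=\sum_X\varphi(X)\,q^{X^tX}.$$
By (2.1) and finite Fourier analysis on the cosets of $2\mathbb Z^{n\times g}$, the images of these maps are $\mathcal J$ and $\mathcal P$.

We use three published results.

- **Theta transformation law** [We]. The finite adelic metaplectic group acts on $\mathcal S_n$ by the Weil representation, commuting with $O_n(\mathbb A_f)$. On its dense subgroup lying over $\mathrm{Sp}_{2g}(\mathbb Q)$, the map $\vartheta_n$ intertwines this action with the slash action, up to scalars.
- **Strong approximation** [OM, §104]. For $n\ge3$ and odd $p$, the product $\mathrm{Spin}_n(\mathbb Q)\,\mathrm{Spin}_n(\mathbb Q_p)$ is dense in $\mathrm{Spin}_n(\mathbb A_f)$.
- **Howe duality** [Wa, GT]. For any prime $\ell$, the largest quotient of the local Weil representation on which $O_n(\mathbb Q_\ell)$ acts by a given character is zero or has a unique irreducible quotient.

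Let $F=\vartheta_g(\varphi_g)=\vartheta_{g+2}(\varphi_{g+2})$ lie in $\mathcal J\cap\mathcal P$. Put $F_n(x)=\vartheta_n(x\varphi_n)$ for $x\in O_n(\mathbb A_f)$.

### Step 1. A Hecke operator with opposite signs on the two sides

Choose $\kappa$ divisible by 4 with two properties. First, both $\varphi_n$ are right invariant under the principal congruence subgroup of level $\kappa$ in $GL_g(\widehat{\mathbb Z})$. Second, at primes not dividing $\kappa$, their local factors are the characteristic functions of the integral matrices. Choose a prime $p\equiv-1 \bmod \kappa$.

Two self-dual $\mathbb Z_p$-lattices are *neighbours* if their intersection has index $p$ in each. The neighbours of $L$ correspond to the isotropic lines in $L/pL$. Let $\delta_n$ be their number. Define
$$(\mathcal K f)(x)=\sum_t\big(f(x)+f(xt)\big),$$
where $t\in O_n(\mathbb Q_p)$ and $t\mathbb Z_p^n$ runs over the neighbours of $\mathbb Z_p^n$.

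The function $F_n$ is right invariant under a compact open subgroup containing $O_n(\mathbb Z_p)$. It is left invariant under $O_n(\mathbb Q)$, up to the character $\det$ when $n=g$. Scalar functions with these properties form a finite-dimensional space. On it $\mathcal K$ is self-adjoint, and
$$\langle\mathcal Kf,f\rangle=\frac12\int_{O_n(\mathbb Q)\backslash O_n(\mathbb A_f)}\sum_t|f(x)+f(xt)|^2\,dx\ \ge0.\tag{6.1}$$
Here $dx$ is the invariant probability measure. We construct one linear operator $\mathbb S$ on formal Fourier series such that
$$\mathbb S\,F_{g+2}(x)=(\mathcal KF_{g+2})(x),\qquad\mathbb S\,F_g(x)=-p\,(\mathcal KF_g)(x).\tag{6.2}$$
This is a form of Eichler's commutation relation.

Let $L\subset\mathbb Q_p^n$ be self-dual, and let $T=X^tX$ be $p$-integral. Define three counts:

- $m$ is the number of neighbours of $L$ containing $X\mathbb Z_p^g$;
- $w$ is the number of index $p$ sublattices of $\mathbb Z_p^g$ that $X$ maps into $L$;
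- $u$ is the number of index $p$ superlattices of $\mathbb Z_p^g$ that $X$ maps into $L$.

Suppose $X\notin L^g$. Then $u=0$. Both $m$ and $w$ vanish unless the image of $X\mathbb Z_p^g$ in $\mathbb Q_p^n/L$ has order $p$. In that case $m=w=1$, the neighbour being $X\mathbb Z_p^g+\{v\in L:X^tv\in\mathbb Z_p^g\}$.

Suppose $X\in L^g$. Then $w=(p^g-1)/(p-1)$, and $m$ counts the isotropic lines in $L/pL$ orthogonal to the columns of $X$. Put $\zeta=e^{2\pi i/p}$ and $\mathfrak g_a=\sum_{y\in\mathbb F_p}\zeta^{ay^2}$. For $a\in\mathbb F_p^\times$ we have $\mathfrak g_a^2=-p$. Counting vectors by additive characters gives
$$1+(p-1)m=p^{n-g-1}\big(1+(p-1)u\big)+p^{-g-1}\sum_{a\ne0}\mathfrak g_a^n\sum_{y\in\mathbb F_p^g}\zeta^{-y^tTy/a},$$
$$1+(p-1)\delta_n=p^{n-1}+p^{-1}\sum_{a\ne0}\mathfrak g_a^n .$$

In both cases, therefore,
$$m+\delta_n\mathbf 1_{L^g}(X)=w+p^{n-g-1}u+b_n(T)\mathbf 1_{L^g}(X),\tag{6.3}$$
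where
$$(p-1)b_n(T)=(p^{n-g-1}-1)(p^g+1)+\sum_{a\ne0}\mathfrak g_a^n\Big(p^{-1}+p^{-g-1}\sum_y\zeta^{-y^tTy/a}\Big).$$
In particular, $b_{g+2}=-p\,b_g$.

Since $-p\equiv1 \bmod \kappa$, each index $p$ sublattice of $\mathbb Z^g$ has a basis matrix $R\equiv I \bmod \kappa$ with $\det R=-p$. Fix one for each sublattice. The matrices $R^*=(R^t)^{-1}$ are bases of the index $p$ superlattices. For a Fourier series with coefficients $c(T)$, define
$$(\mathbb Sc)(T)=\sum_Rc(R^tTR)+p\sum_Rc(R^{*t}TR^*)+b_{g+2}(T)\,c(T)$$
when $T$ is $p$-integral, and $(\mathbb Sc)(T)=0$ otherwise.

The substitutions $X\mapsto XR$ and $X\mapsto XR^*$ do not change the factors of $x\varphi_n$ away from $p$. So for $n=g+2$, (6.2) is exactly (6.3) with $L=x_p\mathbb Z_p^n$. For $n=g$, these substitutions multiply $\det X$ by $-p$ and $-1/p$. The factor at $p$ becomes
$$-pw-u+b_{g+2}\mathbf 1_{L^g}=-p\,(w+p^{-1}u+b_g\mathbf 1_{L^g}),$$
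and (6.2) again follows from (6.3).

### Step 2. The form $F$ is the lift of one character

By (6.1) and (6.2), $F=F_{g+2}(1)$ is a sum of $\mathbb S$-eigenvectors with eigenvalues $\ge0$. Likewise $F=F_g(1)$ is a sum of eigenvectors with eigenvalues $\le0$. So only the eigenvalue 0 occurs.

From now on let $n=g+2$. We have shown that $F=F^0(1)$, where $F^0$ is the projection of $F_n$ to $\ker\mathcal K$.

By (6.1), $F^0$ changes sign between neighbours. Any two self-dual lattices are joined by a chain of neighbours, by the splitting in §3. Hence $F^0(xt)=\nu_p(t)F^0(x)$ for all $t\in O_n(\mathbb Q_p)$. Strong approximation shows that $F^0$ is invariant under the image of $\mathrm{Spin}_n(\mathbb A_f)$. This image is the common kernel of the determinant and the spinor norm, so $F^0$ is a function on a finite abelian group. Expanding in characters gives a finite sum
$$F=\sum_\xi\Theta_\xi(\varphi_n),\qquad\Theta_\xi(\varphi)=\int\vartheta_n(x\varphi)\,\xi(x)\,dx.$$
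Each $\xi$ is a quadratic character of $O_n(\mathbb A_f)$, trivial on $O_n(\mathbb Q)$, with $\xi_p=\nu_p$.

Consider the coefficient of $q^T$ in $\Theta_\xi(\varphi)$. It is zero unless $T=X^tX$ for some rational $X$. In that case let $B_T$ be the orthogonal complement of the columns of $X$. By Witt's theorem the coefficient unfolds to
$$\int_{O(B_T)(\mathbb Q)\backslash O_n(\mathbb A_f)}\varphi(x^{-1}X)\,\xi(x)\,dx.$$
It therefore vanishes unless $\xi$ is trivial on $O(B_T)(\mathbb A_f)$.

Call $T$ *standard* if it is rationally equivalent to $I_g$, that is, if $B_T\cong\mathbb Q^2$. Put $\boldsymbol\nu=\prod_\ell\nu_\ell$.

*Only $\xi=\boldsymbol\nu$ contributes at standard $T$.* A contributing $\xi$ is trivial on the reflection in a unit vector at each prime. So it is the composite of the spinor norm with a character $\omega$ of $\mathbb A_f^\times$. Every positive rational number is a spinor norm when $n\ge3$, so $\omega$ is trivial on $\mathbb Q_{>0}$. It is also trivial on all local norms from $\mathbb Q(i)$, since these are the values of $B_T$. Thus $\omega$ is a character of $\mathbb A_f^\times/\mathbb Q_{>0}=\widehat{\mathbb Z}^\times$ that factors through $(\mathbb Z/4)^\times$. Since $\xi_p\ne1$, we get $\xi=\boldsymbol\nu$.

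*The character $\boldsymbol\nu$ contributes only at standard $T$.* Suppose it is trivial on $O(B_T)(\mathbb A_f)$. Then every nonzero local value of $B_T$ is a norm from $\mathbb Q(i)$. In particular, $B_T$ is anisotropic at every prime $\ell\equiv3 \bmod 4$. This forces $B_T$ to be a plane of square determinant, so its form is $a|z|^2$. The positive number $a$ is a norm everywhere locally, so $B_T\cong\mathbb Q^2$.

Since $F\in\mathcal J$, its coefficients are supported on standard $T$. The two assertions therefore give $F=\Theta_{\boldsymbol\nu}(\varphi_n)$.

### Step 3. Irreducibility

We have proved $\mathcal J\cap\mathcal P\subset\Pi$, where $\Pi=\Theta_{\boldsymbol\nu}(\mathcal S_n)$. The remaining argument is standard; compare [KR, §7].

The space $\Pi$ is stable under $\mathrm{Sp}_{2g}(\mathbb Q)$, and by Step 2 its elements have no singular Fourier coefficients. So they are cusp forms. The Petersson product, together with finite-dimensionality at each level, makes $\Pi$ semisimple.

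On the other hand, $\Pi$ is a quotient of the restricted tensor product of the local $\nu_\ell$-isotypic quotients of the Weil representation. By Howe duality, this product has at most one irreducible quotient. Hence $\Pi$ is irreducible or zero.

By Theorem A, the stable subspace $\mathcal J\cap\mathcal P$ of $\Pi$ contains $\Xi_g\ne0$. It therefore equals $\Pi$, is irreducible, and is spanned by the transforms of $\Xi_g$. ∎

## References

- [EG] V. Z. Enolski, T. Grava, *Thomae type formulae for singular $Z_N$ curves*, arXiv:math-ph/0602017.
- [Er] R. Erez, *Morphisms of global theta lifts of non-trivial automorphic characters of orthogonal groups*, arXiv:2401.13469.
- [Fa] J. Fay, *On the Riemann–Jacobi formula*, Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II (1979).
- [Fr] G. Frobenius, *Über die constanten Factoren der Thetareihen*, J. reine angew. Math. 98 (1885).
- [GT] W. T. Gan, S. Takeda, *A proof of the Howe duality conjecture*, J. Amer. Math. Soc. 29 (2016).
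- [GS] S. Grushevsky, R. Salvati Manni, *Two generalizations of Jacobi's derivative formula*, arXiv:math/0310106.
- [HPS] J. Hanselman, A. Pieper, S. Schiavone, *Equations of genus 4 curves from their theta constants*, arXiv:2402.03160.
- [I1] J. Igusa, *Theta Functions*, Springer, 1972.
- [I2] J. Igusa, *On Jacobi's derivative formula and its generalizations*, Amer. J. Math. 102 (1980).
- [I3] J. Igusa, *Problems on abelian functions at the time of Poincaré and some at present*, Bull. Amer. Math. Soc. 6 (1982).
- [I4] J. Igusa, *Multiplicity one theorem and problems related to Jacobi's formula*, Amer. J. Math. 105 (1983).
- [K1] M. Kneser, *Klassenzahlen definiter quadratischer Formen*, Arch. Math. 8 (1957).
- [K2] M. Kneser, *Darstellungsmaße indefiniter quadratischer Formen*, Math. Z. 77 (1961).
- [KR] S. Kudla, S. Rallis, *A regularized Siegel–Weil formula: the first term identity*, Ann. of Math. 140 (1994).
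- [OM] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.
- [SP] R. Schulze-Pillot, *Thetareihen positiv definiter quadratischer Formen*, Invent. Math. 75 (1984).
- [Sn] K. Snitz, *Theta correspondence of automorphic characters*, arXiv:math/0509486.
- [Wa] J.-L. Waldspurger, *Démonstration d'une conjecture de dualité de Howe dans le cas $p$-adique, $p\ne2$*, Israel Math. Conf. Proc. 2 (1990).
- [We] A. Weil, *Sur certains groupes d'opérateurs unitaires*, Acta Math. 111 (1964).
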